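\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem*{thmm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nrem}[thm]{Notational remark}
\setlist[enumerate,1]{label=\textup{(\alph*)}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\vt{\vartheta}
\newcommand\bT{\mathbb T}
\newcommand\bR{\mathbb R}
\newcommand\bE{\mathbb E}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cK{\mathcal K}
\newcommand\bo{\bar\omega}
\newcommand\ho{\hat\omega}
\newcommand\gap{\mathfrak g_\ve}
\newcommand\nz{n_{\mathrm Z}}
\newcommand\Leb{\mathrm{Leb}}

\begin{document}
\title[Sharp mixing rates]{Sharp mixing rates for fast-slow partially hyperbolic systems}
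\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $\cC^4$ maps $F_\ve(x,\theta)=(f(x,\theta),\theta+\ve\omega(x,\theta))$ of $\bT^2$, where $f(\cdot,\theta)$ is expanding and $\omega(\cdot,\theta)$ is never cohomologous to a constant. Nothing is assumed about the central Lyapunov exponent. The spectral gap of the transfer operator is $(\kappa+o(1))\ve$ if the averaged flow has one sink, and $(\gamma+o(1))\ve^2$ if the averaged drift has no zeros or vanishes identically. We identify $\kappa$ and $\gamma$. If there are several sinks, each contributes one eigenvalue exponentially close to $1$. This removes the contraction hypothesis and the logarithmic loss from a theorem of De~Simoi and Liverani, and proves their conjecture on drifts without zeros.
\end{abstract}
\maketitle

\section{Introduction}
In a fast-slow system a chaotic variable drives a second variable, which moves by $O(\ve)$ at each step. Averaging theory describes the slow variable on time scales such as $\ve^{-1}$ and $\ve^{-2}$ \cite{Do,Ki,DL18}. The number of physical measures and their rate of mixing are harder to find, since they involve arbitrarily long times at a fixed $\ve$. Moreover the map is only partially hyperbolic, and its central Lyapunov exponent is small and can have either sign \cite{DLPV}.

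De~Simoi and Liverani \cite{DL16} obtained quantitative answers for the maps \eqref{eq:map} below. They assume that the averaged flow has hyperbolic sinks, and that the centre direction is contracted on average at each of them. For one sink they prove that correlations decay at rate $c\ve/\log\ve^{-1}$. De~Simoi, Fernando and Fleming-V\'azquez \cite{DFF} reached the same rate for one sink at which the centre is expanded on average, under a stronger non-cohomology condition. Both proofs use couplings that depend on the sign of the exponent. Castorrini and Liverani \cite{CL} proved quasi-compactness of the transfer operator whatever this sign, under a bound on $\partial_\theta f$. Their estimates do not control the spectral gap or the number of physical measures as $\ve\to0$. The recent Dolgopyat estimates of \cite{CF} concern a fixed map.

These papers leave three problems open. The first is to dispense with hypotheses on the central exponent, which may vanish or change sign from one sink to another. The second is to decide whether the logarithm is needed; the rate $c\ve$ is expected in \cite{DFF}. The third is to treat an averaged drift without zeros. For that case \cite[Section~11]{DL16} conjectures generic exponential mixing, at a rate no better than $\ve^2$; see also \cite{DLPV}.

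We solve all three, and find the sharp constants in front of $\ve$ and $\ve^2$. The main tool is a Lasota--Yorke inequality whose constants do not depend on $\ve$. It leads to a local limit theorem in total variation, and hence to the spectrum near $1$.

\section{The model and the results}
\subsection{The model}
Let $\bT=\bR/\mathbb Z$, $f\in\cC^4(\bT^2,\bT)$ and $\omega\in\cC^4(\bT^2,\bR)$, with $\partial_xf\ge\lambda>1$. Set
\begin{equation}\label{eq:map}
F_\ve(x,\theta)=(f(x,\theta),\theta+\ve\omega(x,\theta)).
\end{equation}
Let $\rho(\cdot,\theta)$ be the invariant probability density of $f_\theta=f(\cdot,\theta)$. Define $\bo(\theta)=\int\omega\rho\,dx$, $\ho=\omega-\bo$ and
\[
\sigma^2(\theta)=\int\ho^2\rho\,dx+2\sum_{n\ge1}\int\ho(f_\theta^nx,\theta)\,\ho(x,\theta)\rho(x,\theta)\,dx .
\]
The flow of $\dot\theta=\bo(\theta)$ is denoted by $\Phi_t$. We keep the labels of \cite{DL16} for the hypotheses. The only standing one is
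\begin{itemize}
\item[(A0)] there is no $\theta$ for which $\omega(\cdot,\theta)=\Psi\circ f_\theta-\Psi+\text{const}$ with $\Psi$ continuous.
\end{itemize}
It is classical that (A0) implies $\sigma^2>0$. Some statements also assume
\begin{itemize}
\item[(A1)] $\bo$ has zeros, and they are all non-degenerate.
\end{itemize}
Then $\Phi_t$ has $\nz$ sinks $\theta_{i,-}$ and $\nz$ sources $\theta_{i,+}$, and we put
\[
\kappa_\pm=\min_i|\bo'(\theta_{i,\pm})|,\qquad\kappa=\min\{\kappa_-,\kappa_+\}.
\]
Let $\Omega(\theta)$ be the interval of averages of $\omega(\cdot,\theta)$ under $f_\theta$-invariant probabilities. A Lipschitz path $h:[0,T]\to\bT$ is \emph{admissible} if its Clarke derivative at each $s$ lies in the interior of $\Omega(h(s))$. The last hypothesis, used only for several sinks, is
\begin{itemize}
\item[(A3)] every $\theta\in\bT$ is the starting point of an admissible path ending at $\theta_{1,-}$.
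\end{itemize}
If $\bo$ has no zeros, set
\begin{equation}\label{eq:gamma}
T_0=\int_\bT\frac{d\theta}{|\bo|},\qquad\gamma=\frac{2\pi^2}{T_0^3}\int_\bT\frac{\sigma^2}{|\bo|^3}\,d\theta .
\end{equation}
If $\bo\equiv0$, let $\gamma>0$ be the spectral gap of the diffusion operator $D$ in \eqref{eq:D}.

\subsection{The results}
An invariant probability is \emph{physical} if its ergodic basin has positive Lebesgue measure; these are the SRB measures of \cite{DL16}. Let $L_\ve$ be the transfer operator of $F_\ve$ with respect to Lebesgue measure. Let $H^1=H^1(\bT^2)$ be the Sobolev space, and $H^1_*$ its subspace of functions with zero integral. The \emph{spectral gap} $\gap$ is defined by requiring that $e^{-\gap}$ be the spectral radius of $L_\ve$ on $H^1_*$.

Fix $\alpha,\beta\in(0,1]$, and suppose that there is a unique physical measure $\mu_\ve$. We say that \emph{correlations decay at rate $c_\ve$} if there is $C$ such that
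\begin{equation}\label{eq:decay}
\big|\Leb(A\cdot B\circ F_\ve^n)-\Leb(A)\mu_\ve(B)\big|\le C\sup_\theta\|A(\cdot,\theta)\|_{\cC^\alpha}\sup_x\|B(x,\cdot)\|_{\cC^\beta}\,e^{-c_\ve n}
\end{equation}
for all small $\ve$, all $n\ge0$ and all measurable $A,B$.

\begin{thmm}
Assume \textup{(A0)}. The following hold for all sufficiently small $\ve>0$.
\begin{enumerate}
\item $L_\ve$ is quasi-compact on $H^1$, and $1$ is its only eigenvalue of modulus one. There are finitely many physical measures. They have densities in $H^1$, each is exponentially mixing, and their basins cover almost all of $\bT^2$.
\item If \textup{(A1)} holds with $\nz=1$, the physical measure is unique and
\[
\gap=(\kappa+o(1))\,\ve .
\]
Correlations decay at rate $\kappa'\ve$ for every $\kappa'<\min\{\beta\kappa_-,\kappa_+\}$, and for no $\kappa'$ above this value.
\item If $\bo$ has no zeros, or if $\bo\equiv0$, the physical measure is unique and
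\[
\gap=(\gamma+o(1))\,\ve^2 .
\]
Correlations decay at rate $\gamma'\ve^2$ for every $\gamma'<\gamma$, and for no $\gamma'>\gamma$.
\item If \textup{(A1)} holds with $\nz\ge2$, there are at most $\nz$ physical measures. Given $\kappa'<\kappa$, for small $\ve$ the spectrum in $\{|z|>e^{-\kappa'\ve}\}$ consists of exactly $\nz$ eigenvalues, counted with multiplicity. They all lie within $e^{-c/\ve}$ of $1$. If \textup{(A3)} holds too, the physical measure is unique,
\[
e^{-C/\ve}\le\gap\le e^{-c/\ve},
\]
and correlations decay at rate $e^{-C/\ve}$.
\end{enumerate}
\end{thmm}

\begin{rem}
Two hypotheses of \cite{DL16} have been dropped: \textup{(A2)}, the central contraction at the sinks, and \textup{(A4)}, a non-degeneracy condition on the sets $\Omega(\theta)$. The rate there has the form $\alpha\beta c_\ve$, with constants independent of $\alpha,\beta$. That form follows from our case $\alpha=\beta=1$ by mollification. Since \textup{(A0)} is open and dense \cite{DL18}, parts \textup{(b)--(d)} together cover an open and dense set of $\omega$.
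\end{rem}

\begin{rem}\label{r:bounded}
In case \textup{(b)} we also bound the left side of \eqref{eq:decay} by
\[
C\|A\|_{\cC^1}\|B\|_\infty\min\{1,\ve^{-1/2}e^{-\kappa'\ve n}\},\qquad\kappa'<\kappa .
\]
This implies the estimate of \cite{DFF} for bounded $B$.
\end{rem}

\subsection{Overview and structure of the paper}
Section~\ref{s:geom} collects estimates on standard pairs, in the manner of \cite{Do,DL16,DL18}. Section~\ref{s:LY} proves the uniform Lasota--Yorke inequality. That transversality of unstable cones produces smoothness is an idea of Tsujii \cite{Ts}; see also \cite{AGT}, and \cite{BE,CL} for the link with (A0). We use it on cells of height $O(\ve)$, through one integration by parts of a Jacobian determinant. Section~\ref{s:llt} combines this with a two-scale expansion. The outcome is a total variation counterpart of the local limit theorem of \cite{DL18}, without its error rate. Sections~\ref{s:diff} and~\ref{s:sinks} locate the spectrum; the weights in Section~\ref{s:sinks} are modelled on Harris' theorem \cite{HM}. Section~\ref{s:proof} completes the proof.

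\begin{nrem}
We write $F=F_\ve$, $L=L_\ve$ and $(x_n,\theta_n)=F^n(x_0,\theta_0)$. The $L^1$ norm is $\|\cdot\|_1$. The constants $C,c>0$ and $\tau\in(0,1)$ are independent of $\ve$ and $n$, and may change from line to line. The symbol $o(1)$ refers to $\ve\to0$ with all other parameters fixed. We put $\cC^{k-}=\bigcap_{s<k}\cC^s$.
\end{nrem}

\section{Geometry and standard pairs}\label{s:geom}
\subsection{The fast maps}
Let $P_\theta$ be the transfer operator of $f_\theta$. The following facts are classical \cite{Ba} and hold uniformly in $\theta$. The map $f_\theta$ is exact. If $\int g=0$, then $\|P_\theta^ng\|\le C\tau^n\|g\|$ in $BV$ and in $\cC^s$, $0<s\le1$. Also
\begin{equation}\label{eq:pert}
\|(P_\theta-P_{\theta'})g\|_1\le C|\theta-\theta'|\,\|g\|_{BV}\quad\text{for all }g\in BV.
\end{equation}

The operator $L_0$ acts as $P_\theta$ on each fibre. The inverse branches of $F_0^n$ have derivatives of order at most $4$ bounded uniformly in $n$. The logarithms of their Jacobians have derivatives of order at most $3$ bounded by $Cn$. Hence $\|L_0^n\|_{\cC^s(\bT^2)}\le C(1+n)^3$ for $0\le s\le3$. Interpolate this with the exponential decay in $\cC^0$. On functions with zero integral over each fibre, we find that
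\[
S=\sum_{n\ge0}L_0^n\quad\text{maps }\cC^s(\bT^2)\text{ to }\cC^{s'}(\bT^2),\qquad 0<s'<s\le3 .
\]
In particular $\rho=1+S(L_01-1)$, $\bo$ and $\sigma^2$ belong to $\cC^{3-}$.

\subsection{The centre direction}
For small $\ve$ and suitable constants, $dF$ preserves the unstable cone $\{|\eta|\le c_1\ve|\xi|\}$ and $dF^{-1}$ preserves the centre cone $\{|\xi|\le C|\eta|\}$; compare \cite[Section~4]{DL16}. Define $s_n,\mu_n$ by $dF^n(s_n,1)=(0,\mu_n)$. Then $|s_n|\le C$, $|\mu_n|\le e^{C\ve n}$ and
\begin{equation}\label{eq:sn}
s_n=\frac{(1+\ve\partial_\theta\omega)\,s_{n-1}\circ F-\partial_\theta f}{\partial_xf-\ve\partial_x\omega\cdot s_{n-1}\circ F}.
\end{equation}

\begin{lem}\label{l:centre}
If $w$ is Lipschitz, and $B$ is bounded, measurable and Lipschitz in $\theta$, then
\[
\Big|\int\partial_\theta w\cdot B\circ F^n\Big|\le C(1+n)e^{C\ve n}(\|w\|_\infty+\|\partial_xw\|_\infty)(\|B\|_\infty+\|\partial_\theta B\|_\infty).
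\]
\end{lem}
\begin{proof}
Let $a_n$ be the supremum of the derivatives of $s_n$ along unstable vectors $(1,\eta)$. The map $dF$ stretches such vectors by $\partial_xf+O(\ve)$. The derivative of the right side of \eqref{eq:sn} in $s_{n-1}\circ F$ is $(1+O(\ve))/\partial_xf$. Thus $a_n\le C+(1+C\ve)a_{n-1}$, and $|\partial_xs_n|\le Cne^{C\ve n}$. By approximation we may take $B$ smooth. Write $\partial_\theta=(s_n\partial_x+\partial_\theta)-s_n\partial_x$ and integrate the first term by parts. The integral becomes
\[
-\int(s_n\partial_xw+w\,\partial_xs_n)\,B\circ F^n-\int w\,\mu_n\,(\partial_\theta B)\circ F^n.\qedhere
\]
\end{proof}

\subsection{Standard pairs}
A \emph{standard pair} is the graph of a function $g$ over an interval $I\subset\bR$ with $1\le|I|\le2$, together with a probability density $\varrho$ on $I$. We require $|g'|\le c_1\ve$, $|g''|\le c_2\ve$ and $|\varrho'|\le c_3\varrho$. It is viewed as a probability on $\bT^2$, and its \emph{height} is any value of $g$. For suitable $c_i$, the image of a standard pair can be cut into standard pairs. This is the usual distortion computation \cite[Proposition~5.2]{DL16}, carried out on the universal cover.

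Repeating the cutting gives increasing partitions $\cF_n$ of $I$. Conditioned on an atom of $\cF_n$, the point $(x_n,\theta_n)$ is distributed as a standard pair. On such an atom $(x_k,\theta_k)$ varies by at most $C\tau^{n-k}$, for $k\le n$. Each atom of $\cF_n$ has probability at least $e^{-Cn}$.

\begin{lem}\label{l:dev}
For a standard pair at height $\theta_*$, for $n\le T/\ve$ and for $l\ge2$,
\[
\big(\bE|\theta_n-\Phi_{\ve n}\theta_*|^l\big)^{1/l}\le C_T\sqrt{l\ve}.
\]
\end{lem}
\begin{proof}
Put $\xi_k=\ho(x_k,\theta_k)$. We first show that
\begin{equation}\label{eq:cond}
|\bE\xi_m|\le C(\tau^m+\ve m^2).
\end{equation}
We may assume $\ve m^2\le1$. Work with lifts, regard $x_i$ as a function on $I$, and set $y_i=f_{\theta_*}^{i-m}(x_m)$. Since $|\theta_i-\theta_*|\le C\ve m$ for $i\le m$, backward contraction gives $|y_i-x_i|\le C\ve m$. Now $x_{i+1}'/x_i'=\partial_xf(x_i,\theta_i)+O(\ve)$ and $y_{i+1}'/y_i'=\partial_xf(y_i,\theta_*)$. Hence $y_0'=1+O(\ve m^2)$. So the law of $y_0$ is within $C\ve m^2$, in total variation, of the $BV$ density $\varrho1_I$. As $\xi_m=\ho(f_{\theta_*}^my_0,\theta_*)+O(\ve m)$, mixing of $f_{\theta_*}$ gives \eqref{eq:cond}.

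Take $M=O(\log\ve^{-1})$ with $\tau^M\le\ve$, and let $\cF_j$ be trivial for $j\le0$. Applying \eqref{eq:cond} on atoms gives
\[
\xi_k=\sum_{|i|\le M}\big(\bE[\xi_k|\cF_{k+i}]-\bE[\xi_k|\cF_{k+i-1}]\big)+O(\tau^k+\ve M^2),
\]
where the $i$-th term is $O(\tau^{|i|}+\ve M^2)$. For fixed $i$ these terms are martingale differences in $k$. By Azuma's inequality, $\sum_{k<n}\xi_k$ has $L^l$ norm at most $C\sqrt{ln}+C_TM^2$. Finally,
\[
\theta_n-\Phi_{\ve n}\theta_*=\ve\sum_{k<n}\xi_k+\ve\sum_{k<n}\big(\bo(\theta_k)-\bo(\Phi_{\ve k}\theta_*)\big)+O_T(\ve),
\]
and Gr\"onwall's inequality in $L^l$ concludes the proof.
\end{proof}

Under (A1), let $U_i(r)=\{(x,\theta):|\theta-\theta_{i,-}|<r\}$.

\begin{cor}\label{c:conf}
Fix a small $r>0$. For a standard pair in $U_i(r)$, the probability of leaving $U_i(2r)$ by time $n$ is at most $Cne^{-c/\ve}$.
\end{cor}
\begin{proof}
Use Markov's inequality in Lemma~\ref{l:dev}, with $l$ a small multiple of $1/\ve$. Outside probability $Ce^{-c/\ve}$, the orbit stays in $U_i(2r)$ for $\lfloor1/\ve\rfloor$ steps and ends on a standard pair in $U_i(r)$. Now iterate.
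\end{proof}

The next lemma is a variant of \cite[Theorem~6.3]{DL16}.

\begin{lem}\label{l:steer}
Assume \textup{(A1)} and \textup{(A3)}, and fix a small $r>0$. There is $C_1$ such that every standard pair gives probability at least $e^{-C_1/\ve}$ to the event that $(x_n,\theta_n)\in U_1(2r)$ for all $C_1/\ve\le n\le\ve^{-4}$.
\end{lem}
\begin{proof}
Write $\Omega=[\omega^-,\omega^+]$. The functions $\omega^\pm$ are continuous, because nearby maps $f_\theta$ are conjugate by homeomorphisms close to the identity \cite[Lemma~6.2]{DL16}. The graph of a Clarke derivative is compact. So each admissible path $h$ has constants $a>0$ and $r_0\in(0,r)$ with
\[
\omega^-(\theta)+a\le h'(s)\le\omega^+(\theta)-a\quad\text{for a.e. }s\text{ and all }|\theta-h(s)|\le r_0 .
\]
By compactness there are finitely many such paths ending at $\theta_{1,-}$, such that every height is within $r_0/4$ of $h(0)$ for one of them.

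Fix $m$, and consider a standard pair at height $\theta$. Integration against a maximizing measure shows that some $x_*$ has $\sum_{i<m}\omega(f_\theta^ix_*,\theta)\ge m\omega^+(\theta)$. The pair has a point above $x_*$. On the atom of $\cF_m$ containing it, $\theta_m-\theta_0\ge\ve(m\omega^+(\theta)-C)$ for small $\ve$, with $C$ independent of $m$. Likewise $\theta_m-\theta_0\le\ve(m\omega^-(\theta)+C)$ on some atom.

Take $m>C/a$. In successive blocks of $m$ steps, choose an atom of the first kind if the current height is below $h$, and of the second kind otherwise. In each block $\theta_n-h(\ve n)$ changes by $O(m\ve)$, and it moves towards $0$ unless it is already $O(\ve)$. Its modulus therefore stays below $r_0/2$. After $O(1/\ve)$ steps we reach a standard pair in $U_1(r)$, with probability at least $e^{-C/\ve}$. Apply Corollary~\ref{c:conf}.
\end{proof}

\section{A uniform Lasota--Yorke inequality}\label{s:LY}
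\subsection{Transversality}
For a local inverse branch $h$ of $f_\theta^n$, put
\[
J_h^0=h',\qquad s_h^0=\frac d{dx}\sum_{i<n}\omega(f_\theta^i(h(x)),\theta).
\]
Then $J_h^0\le\lambda^{-n}$, $\sum_hJ_h^0\le C$ and $|s_h^0|\le C$.

\begin{lem}\label{l:trans}
For every $\eta>0$ there is $\delta>0$ such that, for all large $n$ and all $x,\theta,s$,
\[
\sum_{h:\ |s_h^0(x)-s|\le3\delta}J_h^0(x)\le\eta .
\]
\end{lem}
\begin{proof}
Choose a backward orbit $(x_{-j})$ of $x$ at random, passing from $x$ to a preimage $x'$ with probability $\rho(x',\theta)/(\rho(x,\theta)f_\theta'(x'))$. Let $\nu_{x,\theta}$ be the law of
\[
\sum_{j\ge1}\partial_x\omega(x_{-j},\theta)/(f_\theta^j)'(x_{-j}).
\]
The $n$-th partial sum equals $s^0_h$ for a random branch $h$, whose probability is comparable to $J^0_h$. The remainder is $O(\lambda^{-n})$. Moreover $\nu_{x,\theta}$ is weakly continuous in $(x,\theta)$. By compactness it suffices to show that no $\nu_{x,\theta}$ has an atom.

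Fix $\theta$. Suppose that the upper semicontinuous function $\nu_{x,\theta}(\{s\})$ has a positive maximum, and let $Y$ be the compact set of $(x,s)$ where it is attained. The value at $(x,s)$ is a convex combination, with positive weights, of the values at
\[
\big(x',\,f_\theta'(x')s-\partial_x\omega(x',\theta)\big),\qquad f_\theta(x')=x .
\]
Hence $(x,s)\in Y$ implies that all these points are in $Y$. Preimages are dense, so $Y$ projects onto $\bT$. Two points of $Y$ over the same $x$ would separate exponentially under this operation, which is impossible. Thus $Y$ is the graph of a continuous function $s$, and $\partial_x\omega=f_\theta'\cdot s\circ f_\theta-s$. Integration gives $(\deg f_\theta-1)\int s=0$. So $s=\Psi'$ for a function $\Psi$ on $\bT$, and this contradicts (A0).
\end{proof}

\subsection{The inequality}
We magnify the slow variable by setting $\theta=\vt+\ve y$. Then $F$ lifts to the covering map of $\bT\times\bR$ given by
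\[
\tilde F_{\vt,\ve}(x,y)=\big(f(x,\vt+\ve y),\,y+\omega(x,\vt+\ve y)\big).
\]
This makes sense also for $\ve=0$. Let $\tilde L=\tilde L_{\vt,\ve}$ be its transfer operator, and let $\tilde H^1$ be the Sobolev space in the variables $(x,y)$.

\begin{lem}\label{l:H1}
For every $a>0$ there are $n$, $C_n$ and $\ve_n>0$ such that, for all $\vt$ and $0\le\ve\le\ve_n$,
\[
\|\tilde L^nu\|_{\tilde H^1}\le a\|u\|_{\tilde H^1}+C_n\|u\|_{L^2}.
\]
\end{lem}
\begin{proof}
We may take $u$ real, smooth and compactly supported. Let $\eta,\delta$ be as in Lemma~\ref{l:trans}, and let $n$ be large. Write $\tilde L^nu=\sum_hu_h$, where $h$ runs over the local inverse branches of $\tilde F^n$, $J_h=\det dh$ and $u_h=J_h\cdot u\circ h$. At $(x,y)$ these branches correspond to those of $f_\theta^n$, with $\theta=\vt+\ve y$, and
\[
dh=\begin{pmatrix}J_h^0&0\\-s_h^0&1\end{pmatrix}+O_n(\ve).
\]
Their derivatives up to order $4$ are bounded by $C_n$. Let $-s_h$ be the lower left entry of $dh$, and put
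\[
Y_h=\partial_yu_h,\qquad X_h=(\partial_x+s_h\partial_y)u_h,\qquad g_h=(|\nabla u|+C_n|u|)\circ h,\qquad\Lambda=\sum_hJ_hg_h^2 .
\]
For $C_n$ large and $\ve\le\ve_n$ we have
\[
|Y_h|\le2J_hg_h,\qquad|X_h|\le2\lambda^{-n}J_hg_h,\qquad\Big(\sum_hJ_hg_h\Big)^2\le C\Lambda .
\]
A change of variables gives $\int\Lambda\le2\|\nabla u\|_{L^2}^2+C_n\|u\|_{L^2}^2$.

The two derivatives of $\tilde L^nu$ are $\sum Y_h$ and $\sum X_h-\sum s_hY_h$. It therefore suffices to estimate $\int\sum_{h,h'}c_hc_{h'}Y_hY_{h'}$ for $c_h=1$ and for $c_h=s_h$. Let $\zeta:\bR\to[0,1]$ be smooth, equal to $1$ on $[-\delta,\delta]$ and supported in $[-2\delta,2\delta]$. Split each term using $\zeta(s_{h'}-s_h)$. By Lemma~\ref{l:trans} and $2g_hg_{h'}\le g_h^2+g_{h'}^2$,
\[
\sum_{h,h'}\zeta(s_{h'}-s_h)\,|c_hc_{h'}Y_hY_{h'}|\le C\eta\Lambda .
\]
For the remaining part we use the identity
\[
(s_{h'}-s_h)Y_hY_{h'}=(\partial_xu_h\,\partial_yu_{h'}-\partial_yu_h\,\partial_xu_{h'})-X_hY_{h'}+Y_hX_{h'} .
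\]
Multiply it by
\[
k_{hh'}=c_hc_{h'}\,\frac{1-\zeta(s_{h'}-s_h)}{s_{h'}-s_h}=O(\delta^{-1})
\]
and sum over $h,h'$. The last two terms contribute at most $C\delta^{-1}\lambda^{-n}\Lambda$. The form $\sum k_{hh'}u_h\,du_{h'}$ does not depend on the labelling of the branches, so it is globally defined. By Stokes' theorem the first term contributes
\[
\int\sum_{h,h'}k_{hh'}\,du_h\wedge du_{h'}=-\int\sum_{h,h'}u_h\,dk_{hh'}\wedge du_{h'},
\]
which is at most $C_{n,\delta}\|u\|_{L^2}\|u\|_{\tilde H^1}$. Altogether,
\[
\|\tilde L^nu\|_{\tilde H^1}^2\le C(\eta+\delta^{-1}\lambda^{-n})\|u\|_{\tilde H^1}^2+C_{n,\delta}\|u\|_{L^2}\|u\|_{\tilde H^1}.
\]
Choose $\eta$ small, then $n$ large, and use Young's inequality.
\end{proof}

Fix a smooth $\chi\ge0$, supported in $(-1,1)$, whose integer translates sum to $1$. For a constant $R\ge1$ chosen below, take equally spaced points $\vt_j\in\bT$ with spacing $\Delta\in[R\ve,2R\ve]$. Put $\chi_j(\theta)=\chi((\theta-\vt_j)/\Delta)$, and call $\{|\theta-\vt_j|\le\Delta\}$ the $j$-th \emph{cell}. A \emph{weight} is a function $V>0$ on $\bT$, which may depend on $\ve$, such that $\log V$ has Lipschitz constant $O(\ve^{-1/2})$. Define
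\[
\|u\|_V=\ve\sum_jV(\vt_j)\|\chi_ju\|_{\tilde H^1},\qquad|u|_V=\int V|u|\,dx\,d\theta .
\]
We write $\|u\|$ when $V=1$. For fixed $\ve$, each $\|\cdot\|_V$ is equivalent to the $H^1$ norm. Uniformly in $\ve$ we have $\|Lu\|_V\le C\|u\|_V$ and $\|u\|_V\le C\|u\|_{\cC^1}\int V$. We also have
\begin{equation}\label{eq:elem}
|u|_V+\int V(\theta)\|u(\cdot,\theta)\|_{H^1(\bT)}\,d\theta+\sum_jV(\vt_j)\|\chi_ju\|\le C\|u\|_V .
\end{equation}

\begin{prop}\label{p:LY}
There is $R$ such that, for every weight and all small $\ve$,
\begin{equation}\label{eq:LYV}
\|L^nu\|_V\le C\tau^n\|u\|_V+C\sum_{k<n}\tau^{n-k}|L^ku|_V .
\end{equation}
In particular, for some $C_0\ge1$ and with $n_\ve=\lceil\log\ve^{-1}\rceil$,
\begin{gather}
\|L^nu\|\le C_0\tau^n\|u\|+C_0\|u\|_1,\label{eq:LY}\\
\|L^{n_\ve}u\|_V\le o(1)\|u\|_V+C|u|_V.\label{eq:reg}
\end{gather}
\end{prop}
\begin{proof}
Take $a,n$ as in Lemma~\ref{l:H1}, and $R=1+n\|\omega\|_\infty$. The support of $L^n(\chi_ju)$ meets those of at most five $\chi_i$. On these cells $V$ varies by a factor at most $2$ if $\ve$ is small. Multiplication by $\chi_i$ is bounded on $\tilde H^1$ independently of $R$. So, with $C_\chi$ depending only on $\chi$,
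\[
\|L^nu\|_V\le C_\chi\,\ve\sum_jV(\vt_j)\big(a\|\chi_ju\|_{\tilde H^1}+C_n\|\chi_ju\|_{L^2(dxdy)}\big).
\]
We fix $a=1/(4C_\chi)$. On a cell, compactness of the Sobolev embedding gives $C_n\|v\|_{L^2}\le a\|v\|_{\tilde H^1}+C\|v\|_{L^1(dxdy)}$. Thus $\|L^nu\|_V\le\frac12\|u\|_V+C|u|_V$, and iteration yields \eqref{eq:LYV}. The other two bounds follow from $\|Lu\|_1\le\|u\|_1$ and $|Lu|_V\le e^{C\sqrt\ve}|u|_V$.
\end{proof}

\subsection{Local loss of memory}
\begin{lem}\label{l:local}
Given $K,\delta>0$, there is $n_1$ such that the following holds for small $\ve$. If $u\in H^1_*$ is supported in a strip $|\theta-\vt|\le K\ve$, then $\|L^nu\|_1\le\delta\|u\|$ for all $n\ge n_1$.
\end{lem}
\begin{proof}
We first show that $\tilde F=\tilde F_{\vt,0}$ is exact. The proof of Proposition~\ref{p:LY} applies to it on $\bT\times\bR$. It gives $\limsup_n\|\partial_y\tilde L^nu\|_1\le C\|u\|_1$ for smooth, compactly supported $u$. Let $g$ be the indicator of a tail set, so that $g=g_n\circ\tilde F^n$ for every $n$, with $|g_n|\le1$. Since $\tilde L$ commutes with $\partial_y$,
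\[
\Big|\int g\,\partial_yu\Big|=\lim_n\Big|\int g_n\,\partial_y\tilde L^nu\Big|\le C\|u\|_1 .
\]
Hence $\partial_yg\in L^\infty$. As $g$ takes only the values $0$ and $1$, it does not depend on $y$. Then neither do the $g_n$, and exactness of $f_\vt$ shows that $g$ is constant.

By Lin's theorem \cite{Lin}, exactness implies $\|\tilde L_{\vt,0}^nu\|_1\to0$ whenever $u\in L^1$ and $\int u=0$. The unit ball of $\tilde H^1$, restricted to such $u$ supported in $|y|\le K$, is compact in $L^1$. The quantity $\|\tilde L^n_{\vt,\ve}u\|_1$ is continuous in $(\vt,\ve,u)$ and non-increasing in $n$. By Dini's theorem there is $n_1$ for which it is uniformly below $\delta/2$ at $\ve=0$. It is then below $\delta$ for small $\ve$. Projecting to $\bT^2$ proves the lemma.
\end{proof}

\section{From averaged to true dynamics}\label{s:llt}
\subsection{Correctors}
Let $k\in\{0,1,2\}$ and $a\in\cC^{k+1/2}(\bT^2)$. Then $L_\ve a(x,\theta)$ is $\cC^{k+1/2}$ jointly in $(\ve,x,\theta)$. Testing against smooth functions identifies its Taylor expansion:
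\begin{equation}\label{eq:taylor}
La=\sum_{j\le k}\ve^jM_ja+O(\ve^{k+1/2}),\qquad M_ja=\frac{(-1)^j}{j!}\partial_\theta^jL_0(\omega^ja).
\end{equation}
For a function $p$ of $\theta$, define $E_0p=\rho p$ and, successively,
\begin{equation}\label{eq:corr}
\begin{aligned}
D_1p&=\int M_1E_0p\,dx,&E_1&=S(M_1E_0-E_0D_1),\\
D_2p&=\int(M_1E_1+M_2E_0)p\,dx,&E_2&=S(M_1E_1+M_2E_0-E_1D_1-E_0D_2).
\end{aligned}
\end{equation}
Here $S$ is applied to functions with zero fibre integrals, and it commutes with multiplication by functions of $\theta$. Explicitly, $D_1p=-(\bo p)'$ and
\[
E_1p=-SL_0(\ho\rho)\,p'+S\big(\rho\bo'-\partial_\theta L_0(\omega\rho)\big)\,p .
\]
These two coefficients lie in $\cC^{3-}$ and $\cC^{2-}$ respectively. It follows that $E_2p$ is a combination of $p,p',p''$ with coefficients in $\cC^{1-}$. Also
\[
D_2p=\frac12\Big(p\int\omega^2\rho\,dx\Big)''-\Big(\int\omega E_1p\,dx\Big)',
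\]
whose leading coefficient is $\frac12(\sigma^2+\bo^2)$. Therefore, for a real function $\upsilon\in\cC^{2-}$,
\begin{equation}\label{eq:D}
Dp:=D_2p-\tfrac12D_1^2p=\tfrac12(\sigma^2p)''-(\upsilon p)' .
\end{equation}

Put $\cE=E_0+\ve E_1+\ve^2E_2$. For $p=p(t,\theta)$ and $(1+\|\omega\|_\infty)\ve\le w\le2$, we measure regularity at scale $w$ by
\[
[p]_{t,w}=\int_\bT\big\|(s,\eta)\mapsto p(t+ws,\theta+w\eta)\big\|_{\cC^{5/2}([0,1]\times[-1,1])}\,d\theta .
\]
Note that $\|\cE p(t)-\rho p(t)\|_1\le C(\ve/w)[p]_{t,w}$.

\begin{lem}\label{l:step}
Let $Z=\partial_tp-D_1p$. Then, with the right side evaluated at time $t$,
\begin{multline*}
\|L\cE p(t)-\cE p(t+\ve)\|_1\le C(\ve/w)^{5/2}[p]_{t,w}+\ve\|Z-\ve Dp\|_1\\
+C\ve^2\big(\|Z\|_1+\|\partial_\theta Z\|_1+\|\partial_tZ\|_1\big).
\end{multline*}
\end{lem}
\begin{proof}
Write $\approx$ for equality up to $C(\ve/w)^{5/2}[p]_{t,w}$ in $L^1$. For $a\in\cC^{k+1/2}(\bT^2)$ and a function $q$ of $\theta$, summing over the inverse branches of $F$ gives
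\[
L(aq)=\sum_hJ_h\,(a\circ h)\,q(\theta-\ve\,\omega\circ h).
\]
Expand $q$ to order $k$, apply \eqref{eq:taylor} to each $L(\omega^la)$, and use Leibniz' rule. The terms of order at most $k$ add up to $\sum_{j\le k}\ve^jM_j(aq)$. Do this for the terms of $\ve^iE_ip$, with $k=2-i$. All remainders are $\approx0$, so
\[
L\cE p\approx\sum_{i+j\le2}\ve^{i+j}M_jE_ip=\cE p+\rho(\ve D_1p+\ve^2D_2p)+\ve^2E_1D_1p .
\]
The equality follows from \eqref{eq:corr} and $(1-L_0)S=1$. Taylor expansion in time gives
\[
\cE p(t+\ve)\approx\cE p+\rho\big(\ve\partial_tp+\tfrac12\ve^2\partial_t^2p\big)+\ve^2E_1\partial_tp .
\]
Since $\partial_t^2p=D_1^2p+D_1Z+\partial_tZ$, the two right sides differ by
\[
\ve\rho(Z-\ve Dp)+\tfrac12\ve^2\rho(D_1Z+\partial_tZ)+\ve^2E_1Z.\qedhere
\]
\end{proof}

\subsection{A local limit theorem in total variation}
Gaussian densities on $\bT$ are understood to be periodized. Given $T>0$, let $\Gamma_j$ be the Gaussian density with mean $\Phi_T\vt_j$ and variance
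\begin{equation}\label{eq:var}
\ve\int_0^T\exp\Big(2\int_s^T\bo'(\Phi_r\vt_j)\,dr\Big)\sigma^2(\Phi_s\vt_j)\,ds .
\end{equation}
If $\bo$ has no zeros, let $\vf$ be a diffeomorphism of $\bT$ with $\vf'=1/(T_0|\bo|)$. If $\bo\equiv0$, let $\vf$ be the identity.

\begin{thm}\label{t:llt}
The following hold uniformly in $j$ and in $u\in H^1$ supported in the $j$-th cell.
\begin{enumerate}
\item For fixed $T>0$,
\[
\Big\|L^{\lfloor T/\ve\rfloor}u-\Big(\int u\Big)\rho\,\Gamma_j\Big\|_1=o(1)\|u\| .
\]
\item Suppose that $\bo$ has no zeros or $\bo\equiv0$, and fix $t_0\in(0,1]$. For small $\ve$ there is a Gaussian density $G_j$, independent of $u$ and with variance in $[ct_0,Ct_0]$, such that
\[
\Big\|L^{\lfloor t_0\ve^{-2}\rfloor}u-\Big(\int u\Big)\rho\,\vf'\cdot G_j\circ\vf\Big\|_1\le C\sqrt{t_0}\,\|u\| .
\]
The constants do not depend on $t_0$.
\end{enumerate}
\end{thm}
\begin{proof}
In (a), take $\vf$ to be the identity. Define $b$ and $\varsigma$ by $b\circ\vf=\vf'\bo$ and $\varsigma\circ\vf=\vf'\sigma$. In (b) the function $b$ is constant. Fix a large $K$ and solve
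\[
\dot m=b(m),\quad\dot v=2b'(m)v+\ve\varsigma^2(m),\qquad m(0)=\vf(\vt_j),\quad v(0)=K^2\ve^2 .
\]
Let $G(t)$ be the Gaussian density with mean $m(t)$ and variance $v(t)$, and put $p=\vf'\cdot G\circ\vf$. Let $n$ be the number of iterates in the statement. For $k\le n$, $t=\ve k$ and $w=\ve\sqrt{K^2+k}$, the variance $v(t)$ is comparable to $w^2$, and $[p]_{t,w}\le C$. Here and below the constants are independent of $K$; in (a) they depend on $T$.

We compute on $\bR$ and then periodize. Let $z$ denote the argument of $G$ minus $m$, and set $r=b-b(m)-b'(m)z$. From $zG=-vG'$ and $\partial_tG=-b(m)G'+\frac12\dot vG''$ we get
\[
Z=\vf'\cdot\big[(rG)'+\tfrac12\ve\varsigma^2(m)G''\big]\circ\vf .
\]
We have $|r|\le\|b''\|_\infty z^2$ and $|r'|+|\partial_tr|\le C\|b''\|_\infty|z|$. Moreover $Dp=\frac12\varsigma^2(m)\vf'\cdot G''\circ\vf+O(1/w)$ in $L^1$. Hence
\[
\|Z-\ve Dp\|_1\le C(\|b''\|_\infty w+\ve/w),\qquad\|Z\|_1+\|\partial_\theta Z\|_1+\|\partial_tZ\|_1\le C(1+\ve/w^3).
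\]
By Lemma~\ref{l:step}, the error in step $k$ is at most $C[(\ve/w)^{5/2}+\ve^2/w+\|b''\|_\infty\ve w]$. Sum over $k<n$, using that $L$ contracts $L^1$:
\[
\|L^n(\rho p(0))-\rho p(\ve n)\|_1\le C\big(K^{-1/2}+\ve\sqrt n+\|b''\|_\infty\ve^2n\sqrt{K^2+n}\big).
\]
The right side is $CK^{-1/2}+o(1)$ in (a), and at most $C(K^{-1/2}+\sqrt{t_0})$ in (b).

Up to an arbitrarily small $L^1$ error, $\rho p(0)$ is a probability density of bounded norm supported in a strip of height $O(\ve)$ around $\vt_j$. So Lemma~\ref{l:local} gives $\|L^n(u-(\int u)\rho p(0))\|_1=o(1)\|u\|$. In (b), take $K$ of order $1/t_0$. In (a), we have $\|p(\ve n)-\Gamma_j\|_1=o(1)$, and we let $K\to\infty$.
\end{proof}

\section{Averaged dynamics without sinks}\label{s:diff}
The following lemma will provide upper bounds on $\gap$, here and in the next section.

\begin{lem}\label{l:radius}
Let $0<r<r_1$ and $M\ge1$. Let $Q=\cK+E$ be an operator on a complex Banach space. Suppose that the rank and the norm of $\cK$ are at most $M$, and that $\|E\|$ and the spectral radius of $Q$ are at most $r$. Then $\|Q^j\|\le Cr_1^j$, where $C$ depends only on $r,r_1,M$.
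\end{lem}
\begin{proof}
For $|z|>r$ write $z-Q=(1-\cK(z-E)^{-1})(z-E)$. Let $d(z)$ be the determinant of the first factor on the range of $\cK$. It is analytic and has no zeros, and $d(\infty)=1$. It is bounded by some $C$ on $|z|\ge(r+r_1)/2$. Harnack's inequality for $\log(C/|d|)$ gives $|d|\ge c$ on $|z|=r_1$. Cramer's rule now bounds $(z-Q)^{-1}$ on this circle, and Cauchy's formula bounds $Q^j$.
\end{proof}

For the rest of this section, $\bo$ has no zeros or $\bo\equiv0$. Put $e_k=\vf'e^{2\pi ik\vf}$.

When $\bo\equiv0$ we use standard facts on the operator $D$, which is uniformly elliptic with $\cC^{1/2}$ coefficients. It generates a Markov semigroup on $L^1(\bT)$, and $s\mapsto e^{sD}p$ is smooth with values in $\cC^{5/2}$ for $s>0$. Its non-zero eigenvalues have largest real part $-\gamma<0$. If $\int p=0$, then $\|e^{sD}p\|_1\le C_{\gamma'}e^{-\gamma's}\|p\|_1$ for every $\gamma'<\gamma$.

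\begin{lem}\label{l:modes}
Fix $t>0$. The following hold uniformly in $n\le t\ve^{-2}$.
\begin{enumerate}
\item If $\bo$ has no zeros, then $\|L^n(\rho e_k)-z_k^n\rho e_k\|_1=o(1)$ for each $k$, where $z_k=z_k(\ve)$ has modulus $e^{-\gamma k^2\ve^2}$.
\item If $\bo\equiv0$, then $\|L^n(\rho q)-\rho\,e^{\ve^2nD}q\|_1=o(1)$ for each $q\in L^1(\bT)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) We have $D_1e_k=-\nu_0e_k$ with $\nu_0=\pm2\pi ik/T_0$. Set $\nu_1=-\int e^{-2\pi ik\vf}De_k\,d\theta$. Integration by parts gives
\[
\operatorname{Re}\nu_1=2\pi^2k^2\int\sigma^2\vf'^3\,d\theta=\gamma k^2 .
\]
Since $\bo e_k=\pm T_0^{-1}e^{2\pi ik\vf}$, the continuous function $(De_k+\nu_1e_k)/(\bo e_k)$ has zero integral. It is thus uniformly within any given $\eta>0$ of $\zeta'$, for some smooth $\zeta$ on $\bT$. Put
\[
p(s)=e^{-(\nu_0+\ve\nu_1)s}(1+\ve\zeta)e_k .
\]
Then $Z$ and its first derivatives are $O(\ve)$, and
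\[
Z-\ve Dp=\ve\,e^{-(\nu_0+\ve\nu_1)s}\big(\bo e_k\zeta'-\nu_1e_k-De_k\big)+O(\ve^2).
\]
Lemma~\ref{l:step} with $w=1$ bounds the error in each step by $C\eta\ve^2+O(\ve^{5/2})$. Sum over the steps and let $\eta\to0$. This proves the claim with $z_k=e^{-\ve\nu_0-\ve^2\nu_1}$.

(b) By density we may replace $q$ by $e^{s_0D}q$ with $s_0>0$. Then $p(s)=e^{\ve sD}q$ satisfies $Z=\ve Dp$, and the error in each step is $O(\ve^{5/2})$.
\end{proof}

\begin{prop}\label{p:diff}
For $\gamma'<\gamma$, small $\ve$ and $u\in H^1_*$ we have $\|L^nu\|\le C_{\gamma'}e^{-\gamma'\ve^2n}\|u\|$. Moreover $\gap=(\gamma+o(1))\ve^2$.
\end{prop}
\begin{proof}
Let $n_0=\lfloor t_0\ve^{-2}\rfloor$ and $u\in H^1_*$. Apply Theorem~\ref{t:llt}(b) to each $\chi_ju$, and expand $\sum_j(\int\chi_ju)G_j$ in a Fourier series. We obtain linear functionals $c_k$ such that
\begin{equation}\label{eq:fourier}
\Big\|L^{n_0}u-\rho\sum_{k\ne0}c_k(u)e_k\Big\|_1\le C\sqrt{t_0}\,\|u\|,\qquad|c_k(u)|\le e^{-ct_0k^2}\|u\|_1 .
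\end{equation}
Also $\|\sum c_k(u)e_k\|_1\le\|u\|_1$. Fix $\gamma''\in(\gamma',\gamma)$ and $t\ge1$, and let $n=\lfloor t\ve^{-2}\rfloor$. The series has uniformly small tails, so Lemma~\ref{l:modes} applies to it term by term. Together with \eqref{eq:reg}, this gives
\[
\|L^{n_0+n+n_\ve}u\|\le\big(C_{\gamma''}e^{-\gamma''t}+C\sqrt{t_0}+o(1)\big)\|u\| .
\]
Choose $t$ large and then $t_0$ small, so that the factor is at most $e^{-\gamma'(t+2)}$. The powers of $L$ are uniformly bounded by \eqref{eq:LY}, so the first claim follows. In particular $\liminf\gap/\ve^2\ge\gamma$.

Suppose that $\gap\ge\gamma_1\ve^2$ along a sequence $\ve\to0$, with $\gamma_1>\gamma$. Let $N=\lceil\ve^{-2}\rceil$ and let $Q=L^N$ act on $H^1_*$. Put
\[
\cK u=\sum_{0<|k|\le k_0}c_k(u)L^{N-n_0}(\rho e_k).
\]
By \eqref{eq:fourier} and \eqref{eq:LY}, $\|Q-\cK\|\le e^{-\gamma_1}$ if $t_0$ is small, $k_0$ is large and $\ve$ is small. Lemma~\ref{l:radius} gives $\|Q^j\|\le Ce^{-\gamma_2j}$ for some $\gamma_2>\gamma$, uniformly along the sequence.

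Let $q=e_1$ if $\bo$ has no zeros. If $\bo\equiv0$, let $q$ be an eigenfunction of $D$ whose eigenvalue has real part $-\gamma$. In both cases $\rho q\in H^1_*$ has bounded norm. By Lemma~\ref{l:modes}, $\|Q^j(\rho q)\|_1\to e^{-\gamma j}\|q\|_1$ as $\ve\to0$. For large $j$ this is a contradiction.
\end{proof}

\section{Averaged dynamics with sinks}\label{s:sinks}
Throughout this section we assume (A1). Let $d_-(\theta)$ and $d_+(\theta)$ be the distances from $\theta$ to the set of sinks and to the set of sources. For $q_\pm>0$ define
\[
V=\ve^{-q_-/2}(d_-+\sqrt\ve)^{q_-}(d_++\sqrt\ve)^{-q_+},\qquad\kappa_V=\min\{q_-\kappa_-,q_+\kappa_+\}.
\]
This is a weight, $1\le V\le\ve^{-C}$, and
\begin{equation}\label{eq:slow}
V(\theta)\le V(\theta')\Big(1+\frac{|\theta-\theta'|}{\sqrt\ve+\min_\pm d_\pm(\theta)}\Big)^{q_-}\Big(1+\frac{|\theta-\theta'|}{\sqrt\ve+\min_\pm d_\pm(\theta)}\Big)^{q_+}\Big(1+\frac{|\theta-\theta'|}{\sqrt\ve+d_-(\theta')}\Big)^{q_-}.
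\end{equation}
We shall only need two simpler bounds, both immediate from the triangle inequality. For all $\theta,\theta'$,
\begin{equation}\label{eq:slow2}
V(\theta)\le V(\theta')\big(1+|\theta-\theta'|/\sqrt\ve\big)^{q_-+q_+}.
\end{equation}
If $|\theta-\theta'|\le\frac12\min_\pm d_\pm(\theta')$, then $V(\theta)\le CV(\theta')$.

Let $T\ge1$, $N=\lfloor T/\ve\rfloor$ and $Q=L^{N+n_\ve}$. Constants without a subscript do not depend on $T$.

\subsection{Escape and contraction}
\begin{lem}\label{l:weighted}
For small $\ve$ we have $\|L^n\|_V\le C_T$ for $n\le2T/\ve$, and
\begin{equation}\label{eq:wllt}
\Big|L^Nu-\sum_j\Big(\int\chi_ju\Big)\rho\,\Gamma_j\Big|_V=o(1)\|u\|_V .
\end{equation}
There is $R_T$ such that, if $\vt_j$ is at distance at least $R_T\sqrt\ve$ from the zeros of $\bo$, then
\begin{equation}\label{eq:far}
1+\int V\Gamma_j\le Ce^{-\kappa_VT}V(\vt_j).
\end{equation}
\end{lem}
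\begin{proof}
Let $u$ be supported in the $j$-th cell. Then $|u|$ is dominated by $\sup_x|u(x,\theta)|$, whose integral is at most $C\|u\|$ by \eqref{eq:elem}. Horizontal circles with uniform density are standard pairs. Also $V(\Phi_t\vt_j)\le C_TV(\vt_j)$ for $t\le2T$. So Lemma~\ref{l:dev} and \eqref{eq:slow2} give
\[
\int V^2|L^nu|\le C_TV(\vt_j)^2\|u\|,\qquad n\le2T/\ve .
\]
Similarly $\int V^2\Gamma_j\le C_TV(\vt_j)^2$. Apply the Cauchy--Schwarz inequality and sum over the cells. With \eqref{eq:LYV} this gives the first claim, and with Theorem~\ref{t:llt}(a) it gives \eqref{eq:wllt}.

Next let $V_0=d_-^{q_-}d_+^{-q_+}$. An orbit of $\Phi_t$ spends some time near a source, a bounded time in transit, and the rest near a sink. Near a zero $\theta_*$, the distance to $\theta_*$ evolves as $e^{\bo'(\theta_*)t}$ up to bounded factors. Hence $V_0\circ\Phi_T\le Ce^{-\kappa_VT}V_0$.

If $R_T$ is large, both $\vt_j$ and $\Phi_T\vt_j$ are much farther from the zeros than $\sqrt\ve$ and than the standard deviation of $\Gamma_j$. Then $V$ is comparable to $\ve^{-q_-/2}V_0$ at both points. Using \eqref{eq:slow2} on the Gaussian tail, we also get $\int V\Gamma_j\le CV(\Phi_T\vt_j)$. Finally $V(\vt_j)\ge R_T^{q_-}$, which we may take larger than $e^{\kappa_VT}$. This proves \eqref{eq:far}.
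\end{proof}

The remaining cells have $\vt_j=\theta_*+\sqrt\ve z$, where $\theta_*$ is a zero of $\bo$ and $|z|\le R_T$. Put $\nu=\bo'(\theta_*)$. By \eqref{eq:var}, in the variable $(\theta-\theta_*)/\sqrt\ve$ the density $\Gamma_j$ approaches the normal law
\begin{equation}\label{eq:OU}
\mathcal N\Big(ze^{\nu T},\ \sigma^2(\theta_*)\frac{e^{2\nu T}-1}{2\nu}\Big)
\end{equation}
as $\ve\to0$. The convergence is uniform in $z$, and holds in $L^1$ with any polynomial weight. In this variable $V$ is comparable to $(1+|z|)^{q_-}$ near a sink, and to $V(\theta_*)(1+|z|)^{-q_+}$ near a source.

Fix a small $r>0$. Let $\Gamma^i$ be the Gaussian density with mean $\theta_{i,-}$ and variance $\ve\sigma^2(\theta_{i,-})/(2|\bo'(\theta_{i,-})|)$, smoothly cut off to $U_i(r)$ and normalized. Put $\psi_i=L^{n_\ve}(\rho\Gamma^i)$. Then $\|\psi_i\|_V\le C$, and $\psi_i$ is supported in $U_i(2r)$. Let $\pi_i(u)$ be the integral of $u$ over the strip in which $\Phi_t\theta\to\theta_{i,-}$. Then $\cK u=\sum_i\pi_i(u)\psi_i$ is a projection of rank $\nz$, with $\|\cK\|_V\le C$.

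\begin{prop}\label{p:sinks}
Let $q_\pm<1$ and $\kappa'<\kappa_V$. For small $\ve$ there is a projection $\Pi$ of rank $\nz$, commuting with $L$, such that
\begin{equation}\label{eq:proj}
\|\Pi-\cK\|_V\le\tfrac12,\qquad\|L^n(1-\Pi)\|_V\le C_{\kappa'}e^{-\kappa'\ve n}.
\end{equation}
\end{prop}
\begin{proof}
We claim that, for each $j$,
\begin{equation}\label{eq:cell}
\Big|\Big(\int\chi_ju\Big)\rho\,\Gamma_j-\sum_i\pi_i(\chi_ju)\rho\,\Gamma^i\Big|_V\le Ce^{-\kappa_VT}V(\vt_j)\|\chi_ju\|_1 .
\end{equation}
Far from the zeros this follows from \eqref{eq:far}, since $\int V\Gamma^i\le C$.

Near a source $V(\vt_j)\to\infty$, so the terms with $\Gamma^i$ are negligible. The law \eqref{eq:OU} is that of $e^{\nu T}(z+\xi)$, where $\xi$ is centred normal with variance in $[c,C]$. As $q_+<1$,
\[
\bE|e^{\nu T}(z+\xi)|^{-q_+}\le Ce^{-q_+\nu T}(1+|z|)^{-q_+}.
\]
This gives \eqref{eq:cell}.

Near the sink $\theta_{i,-}$ we have $\pi_i(\chi_ju)=\int\chi_ju$, and the other $\pi_{i'}(\chi_ju)$ vanish. Put $y=|z|e^{\nu T}$. The weighted $L^1$ distance from \eqref{eq:OU} to its limit as $T\to\infty$ is at most $C(y+e^{2\nu T})$ if $y\le1$. It is at most $Cy^{q_-}$ if $y>1$. Both bounds are at most $Ce^{q_-\nu T}(1+|z|)^{q_-}$, and \eqref{eq:cell} follows again.

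By \eqref{eq:cell} and Lemma~\ref{l:weighted}, the function $v=L^Nu-\sum_i\pi_i(u)\rho\Gamma^i$ satisfies $|v|_V\le Ce^{-\kappa_VT}\|u\|_V$ and $\|v\|_V\le C_T\|u\|_V$. So \eqref{eq:reg} gives $\|Q-\cK\|_V\le a:=Ce^{-\kappa_VT}$ for small $\ve$.

The resolvent of $\cK$ is bounded by $C(|z|^{-1}+|z-1|^{-1})$. For large $T$, a Neumann series confines the spectrum of $Q$ to the discs of radius $Ca$ about $0$ and $1$. The Riesz projection $\Pi$ for the second disc satisfies $\|\Pi-\cK\|_V\le Ca$, so it has rank $\nz$. Moreover $\|Q^j(1-\Pi)\|_V\le C(Ca)^j$. Fix $T$ so large that $Ca\le\min\{\frac12,e^{-\kappa'(T+1)}\}$, and use $\|L^n\|_V\le C_T$ for the intermediate iterates.
\end{proof}

Since $L$ preserves integrals, \eqref{eq:proj} gives $\int\Pi u=\int u$.

\begin{prop}\label{p:one}
If $\nz=1$, then $\gap=(\kappa+o(1))\ve$.
\end{prop}
\begin{proof}
Here $\Pi$ has rank one, so it vanishes on $H^1_*$. Letting $q_\pm\to1$ gives $\liminf\gap/\ve\ge\kappa$.

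Suppose that $\gap\ge\kappa_1\ve$ along a sequence, with $\kappa<\kappa_1<2\kappa$. Now take $q_\pm=2$, so that $\kappa_V=2\kappa$. In the sum in \eqref{eq:wllt}, discard the cells covered by \eqref{eq:far}. Divide the others into at most $C_T$ groups, in each of which $z$ varies very little. By \eqref{eq:OU} we may use a single $\Gamma_j$ for each group, at the cost of an error $e^{-2\kappa T}\|u\|_V$.

By \eqref{eq:reg}, $Q$ is therefore within $Ce^{-2\kappa T}$ of an operator whose rank and norm are at most $C_T$. Composing with $u\mapsto u-(\int u)\psi_1$, we obtain such a decomposition on $H^1_*$. For large $T$, Lemma~\ref{l:radius} applies with $r=e^{-\kappa_1T}$. It yields $\kappa_2>\kappa$ and $C'$ such that, along the sequence,
\begin{equation}\label{eq:toofast}
\|L^nu\|_V\le C'e^{-\kappa_2\ve n}\|u\|_V,\qquad u\in H^1_*,\ n\ge0 .
\end{equation}

Let $u_\theta=\chi_j/\int\chi_j$, where $\vt_j$ is the grid point nearest to $\theta$. Write $\theta_\pm=\theta_{1,\pm}$, and take $n=\lfloor t/\ve\rfloor$ with $t\ge1$. We apply Theorem~\ref{t:llt}(a) and \eqref{eq:OU} at time $t$, to two functions.

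For $u=u_{\theta_-+\sqrt\ve}-u_{\theta_-}$ we have $\|u\|_V\le C$ and $\liminf_{\ve\to0}\|L^nu\|_1\ge ce^{-\kappa_-t}$.

For $u=u_{\theta_+}-u_{\theta_-}$ we have $\|u\|_V\le CV(\theta_+)$. The integral of $L^nu$ over $|\theta-\theta_+|\le\sqrt\ve$ is at least $ce^{-\kappa_+t}$ for small $\ve$. So $|L^nu|_V\ge ce^{-\kappa_+t}V(\theta_+)$.

For large $t$, one of these two bounds contradicts \eqref{eq:toofast}.
\end{proof}

\subsection{Metastability}
We return to $q_\pm<1$. By \eqref{eq:proj}, the map $\pi=(\pi_1,\dots,\pi_{\nz})$ is an isomorphism from the range of $\Pi$ to $\mathbb C^{\nz}$, with uniformly bounded inverse. Let $v_i$ be the preimage of the $i$-th basis vector.

\begin{lem}\label{l:meta}
If $u$ is a probability density supported in $U_i(3r)$, then
\[
\|L^nu-v_i\|_V\le Ce^{-c/\ve}\|u\|\qquad\text{for }\ve^{-2}\le n\le\ve^{-4}.
\]
The eigenvalues of $L$ on the range of $\Pi$ lie within $e^{-c/\ve}$ of $1$.
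\end{lem}
\begin{proof}
Dominate $u$ by $\sup_xu$ and apply Corollary~\ref{c:conf} to horizontal circles. This gives $|\pi(L^nu)-\pi(v_i)|\le Ce^{-c/\ve}\|u\|$. By \eqref{eq:proj} and $V\le\ve^{-C}$, the same bound holds for $\|(1-\Pi)L^nu\|_V$. Inverting $\pi$ proves the first claim. Taking $u=\psi_i$ at two consecutive times gives $\|Lv_i-v_i\|_V\le Ce^{-c/\ve}$. So the matrix of $L$ in the basis $(v_i)$ is $1+O(e^{-c/\ve})$.
\end{proof}

\begin{prop}\label{p:A3}
If \textup{(A3)} holds, then $\gap\ge e^{-C/\ve}$, and $\|L^nu\|_1\le C\exp(-ne^{-C/\ve})\|u\|$ for $u\in H^1_*$.
\end{prop}
\begin{proof}
Let $C_0$ be as in \eqref{eq:LY}, and put $K=8C_0$, $J=\lceil\ve^{-2}\rceil$ and $J_*=\lfloor\ve^{-4}\rfloor$. Let $u$ be a probability density with $\|u\|\le2K$. We first bound $L^{J_*}u$ from below.

By \eqref{eq:elem}, half of the mass of $u$ lies on circles where $\|u(\cdot,\theta)\|_{H^1}\le C\int u\,dx$. On each of these, $u\ge\frac12\int u\,dx$ on a segment of length $c$. After boundedly many steps, such a segment becomes an average of standard pairs. By Lemma~\ref{l:steer}, a mass at least $e^{-C/\ve}$ stays in $U_1(2r)$ from some time $N_1\le C/\ve$ until time $J_*$.

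Let $\zeta(\theta)\in[0,1]$ be smooth, equal to $1$ on $U_1(2r)$ and supported in $U_1(3r)$. Define
\[
u_0=\zeta L^{N_1}u,\qquad u_{k+1}=\zeta L^Ju_k,\qquad a_k=\int u_k .
\]
Then $e^{-C/\ve}\le a_k\le1$ as long as $N_1+kJ\le J_*$. So $a_{k+1}\ge a_k/2$ for some $k\le C/\ve$. By \eqref{eq:LY} the norms $\|u_k\|$ are bounded, and for this $k$
\[
\|u_{k+1}\|\le C(\tau^J+a_k)\le Ca_{k+1}.
\]
Apply Lemma~\ref{l:meta} to $u_{k+1}/a_{k+1}$. We conclude that $L^{J_*}u\ge e^{-C/\ve}g$, where $g$ is a probability density with $\|g-v_1\|_1\le\frac14$. So the images under $L^{J_*}$ of any two such densities $u$ have a common mass at least $\eta=e^{-C/\ve}$.

Now let $u\in H^1_*$ be real. Its positive and negative parts have norm at most $\|u\|$. If $\|u\|\le K\|u\|_1$, the above applies to them after normalization, and $\|L^{J_*}u\|_1\le(1-\eta)\|u\|_1$. So in all cases
\[
\|L^{J_*}u\|_1\le(1-\eta)\|u\|_1+\eta\|u\|/K .
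\]
Together with \eqref{eq:LY}, this shows that $L^{J_*}$ contracts the norm $\|u\|_1+\eta\|u\|/(2C_0)$ by the factor $1-\eta/2$. Both claims follow.
\end{proof}

\section{Proof of the Main Theorem}\label{s:proof}
\subsection{Physical measures and the spectrum}
The embedding $H^1\subset L^1$ is compact, so \eqref{eq:LY} implies quasi-compactness \cite{He}. For a Markov operator with this property, the peripheral spectral subspace is spanned by finitely many probability densities with disjoint supports, which $L$ permutes \cite{LLY}. Let $h$ be one of them. By \eqref{eq:LY}, $\|h\|\le C_0$.

Each $\chi_jh-L(\chi_jh)$ has zero integral and is supported in a strip of height $O(\ve)$. By Lemma~\ref{l:local} and \eqref{eq:elem}, $\|L^n(h-Lh)\|_1\le1$ for large $n$. If $Lh\ne h$, this norm would equal $2$ for all $n$. So each of these densities $h_i$ is fixed, and $1$ is the only peripheral eigenvalue.

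Consequently, for every $u\in H^1$, $L^nu$ converges exponentially fast to a combination of the $h_i$. Taking $u=Ah_i$ with $A\in\cC^1$ shows that $h_i\Leb$ is exponentially mixing. In particular it is ergodic, and hence physical. The complement $W$ of the union of their basins is invariant, and is null for each $h_i\Leb$. So $\Leb(W)=\lim_n\int_WL^n1=0$. This proves (a), and shows that the number of physical measures is the multiplicity of the eigenvalue $1$.

The statements on the spectrum and on the number of physical measures in (b)--(d) now follow from Propositions~\ref{p:diff}, \ref{p:sinks}, \ref{p:one}, \ref{p:A3} and Lemma~\ref{l:meta}. For the upper bound on $\gap$ in (d), note that the range of $\Pi$ meets $H^1_*$ non-trivially when $\nz\ge2$.

\subsection{Decay of correlations}
Let $h$ be the density of $\mu_\ve$. Normalize $A$ and $B$ so that their norms in \eqref{eq:decay} equal $1$. Given $r\in(0,1]$, put $s=r^{1/3}$. Let $A^s$ be a mollification of $A$ in $x$ at scale $s$, and $B^s$ one of $B$ in $\theta$ at scale $s$. Let $A_r$ be a mollification of $A^s$ in $\theta$ at scale $r$. Then $\|A_r\|_{\cC^1}\le C/r$ and $\int A_r=\int A$. Moreover $A^s-A_r=\partial_\theta w$ with $|w|+|\partial_xw|\le Cr/s$. By Lemma~\ref{l:centre},
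\begin{equation}\label{eq:moll}
\Big|\int(A-A_r)\,B\circ F^n\Big|\le C\big(s^\alpha+s^\beta+(1+n)e^{C\ve n}r/s^2\big).
\end{equation}
Fix a small $\delta>0$. Take $k=\lceil\delta n\rceil$ and $r=\tau^k$, with $\tau$ as in Proposition~\ref{p:LY}. For small $\ve$, the right side of \eqref{eq:moll} is at most $Ce^{-cn}$. Set
\[
w_j=L^j\Big(L^kA_r-h\int A\Big)\in H^1_* .
\]
Then $\|w_0\|\le C$ by \eqref{eq:LY}, and it remains to bound $\int Bw_{n-k}$. Since $\delta$ is arbitrary, Propositions~\ref{p:diff} and~\ref{p:A3} give the stated rates in (c) and (d).

In case (b), take $q_-<\beta$, $q_+<1$ and $\kappa'<\kappa_V$. Here $\Pi u=h\int u$, so $\|h\|_V\le C$ and the powers of $L$ are uniformly bounded in $\|\cdot\|_V$. Since $q_+<1$, we have $\|1\|_V\le C\int V\le C\ve^{-q_-/2}$. Thus $|L^iA_r|_V\le|L^i1|_V\le C\ve^{-q_-/2}$ for all $i$, and \eqref{eq:LYV} gives $\|w_0\|_V\le C\ve^{-q_-/2}$. Now $d_-^{q_-}\le C\ve^{q_-/2}V$, so \eqref{eq:proj} and \eqref{eq:elem} yield
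\begin{equation}\label{eq:wj}
\int d_-(\theta)^{q_-}\|w_j(\cdot,\theta)\|_{H^1(\bT)}\,d\theta\le Ce^{-\kappa'\ve j}.
\end{equation}
Write $\theta_-$ for the sink. Since $|B(x,\theta)-B(x,\theta_-)|\le d_-^{q_-}$, this bounds $\int(B-B(\cdot,\theta_-))w_j$.

The remaining part is at most $\|\bar w_j\|_1$, where $\bar w_j=\int w_j\,d\theta$. This marginal satisfies
\[
\bar w_{j+1}=P_{\theta_-}\bar w_j+\int(P_\theta-P_{\theta_-})w_j(\cdot,\theta)\,d\theta .
\]
By \eqref{eq:pert} and mixing of $f_{\theta_-}$,
\[
\|P_{\theta_-}^i(P_\theta-P_{\theta_-})g\|_1\le C\min\{d_-,\tau^i\}\|g\|_{BV}\le Cd_-^{q_-}\tau^{(1-q_-)i}\|g\|_{BV}.
\]
Also $\int\bar w_0=0$ and $\|\bar w_0\|_{BV}\le C\|w_0\|\le C$. Iterating the recursion and using \eqref{eq:wj}, we get
\[
\|\bar w_j\|_1\le C\tau^j+C\sum_{i<j}\tau^{(1-q_-)i}e^{-\kappa'\ve(j-1-i)}\le Ce^{-\kappa'\ve j}.
\]
Taking $q_-$ close to $\beta$, $q_+$ close to $1$ and $\delta$ small gives the rate in (b). Remark~\ref{r:bounded} follows directly from \eqref{eq:proj}, because $\|A\|_V\le C\ve^{-1/2}\|A\|_{\cC^1}$ when $q_\pm<1$.

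\subsection{Optimality}
In case (b), take $A=1$, $B=d_-^\beta$ and $n=\lfloor t/\ve\rfloor$. Since $\|h\|_V\le C$, we have $\mu_\ve(B)\to0$ as $\ve\to0$. By Lemma~\ref{l:dev}, the left side of \eqref{eq:decay} tends to
\[
\int d_-(\Phi_t\theta)^\beta\,d\theta\ge c\max\{e^{-\beta\kappa_-t},e^{-\kappa_+t}\}.
\]
In case (c), take $q$ as in the proof of Proposition~\ref{p:diff}, and put $A=\rho q$, $B=\bar q$ and $n=\lfloor t\ve^{-2}\rfloor$. By Lemma~\ref{l:modes}, the left side of \eqref{eq:decay} tends to $e^{-\gamma t}\int|q|^2$. Letting $t\to\infty$ excludes any faster rate in either case. The Main Theorem is proved.\qed

\section{Conclusions and open problems}
The central Lyapunov exponent has no influence on the leading order of the mixing rate. With one sink this order is set by the linearized averaged flow, and without zeros by the diffusion of the phase.

Two questions about the present model remain open. For several sinks we have shown that $\log\gap^{-1}$ has order $1/\ve$ under (A3), but we have not identified the constant. It should be expressible through the quasi-potentials of \cite{Ki}. If $\bo$ has degenerate zeros without vanishing identically, only part (a) applies, and the size of the gap presumably depends on the order of vanishing.

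In higher dimensions the expansion of Section~\ref{s:llt} is still available. The integration by parts in Lemma~\ref{l:H1}, however, uses that two different unstable directions span the tangent space, and it would need a substitute.

\end{document}
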